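\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\mesh}{\operatorname{mesh}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}

\title{Effective weak mixing and dimension of the spectrum\\ in area-preserving flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for a typical minimal area-preserving flow with non-degenerate saddles on a surface of genus at least two, the spectral measures of smooth functions are H\"older continuous away from frequency zero. Every bounded part of the spectrum is carried by a set of Hausdorff dimension less than one, while the dimension tends to one at high frequencies. We deduce a logarithmic rate of weak mixing, and a polynomial rate after almost every time change in a family parametrized by the cohomology of the surface. The proofs rest on the cancellations between symmetric logarithmic singularities that Ulcigrai used to rule out mixing.
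\end{abstract}

\section{Definitions and main results}

\subsection{Spectral measures of locally Hamiltonian flows}

Let $S$ be a closed connected oriented surface of genus $g\ge2$ with a smooth area form $\mu$. A smooth closed $1$-form $\omega$ determines a vector field $X$ through $i_X\mu=\omega$. Its flow $\{\varphi_t\}$ preserves $\mu$ and is called \emph{locally Hamiltonian}. We assume that the zero set $\Sigma$ of $\omega$ consists of non-degenerate saddles and that there are no saddle connections, so that the flow is minimal. A property is \emph{typical} if it holds whenever the class of $\omega$ in $H^1(S,\Sigma;\R)$ avoids a set of Lebesgue measure zero.

Write $U_tF=F\circ\varphi_t$. The \emph{spectral measure} $\sigma_F$ of $F\in L^2$ is defined by
\[
\langle U_tF,F\rangle=\int_\R e^{it\xi}\,\ud\sigma_F(\xi).
\]
Ulcigrai proved that the typical flow is weakly mixing \cite{U1} and not mixing \cite{U2}. Answering a question that goes back to \cite[\S6.3.2]{KT}, Fr\c{a}czek, Kanigowski and Ulcigrai \cite{FKU} showed that its spectrum is singular. Thus $\sigma_F$ has no atom away from zero and no absolutely continuous part.

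These results leave open the quantitative problem: how fast is the weak mixing, and what is the Hausdorff dimension of the spectrum? To our knowledge, no rate and no non-trivial bound on the dimension were known for these flows. Our main result strengthens both \cite{U1} and the singularity theorem of \cite{FKU} for them.

\begin{thm}\label{main}
The typical flow has the following properties.
\begin{itemize}
\item[(i)] There are $C,c>0$ such that, for all $F\in C^1(S)$, $\xi\in\R$ and $0<r\le1$,
\[
\sigma_F([\xi-r,\xi+r])\le C\,\|F\|_{C^1}^2\; r^{\,c\min(1,|\xi|^3)}.
\]
\item[(ii)] For every $R>0$ there is a Borel set $Z$ of Hausdorff dimension less than $1$ such that $\sigma_F([-R,R]\setminus Z)=0$ for all $F\in L^2$.
\item[(iii)] For every $\eta>0$ there is $R>0$ such that $\sigma_F(Z\setminus[-R,R])=0$ for all $F\in L^2$ and all Borel sets $Z$ of Hausdorff dimension less than $1-\eta$.
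\end{itemize}
\end{thm}

So the dimension of the spectrum stays away from $0$ and $1$ on compact sets of non-zero frequencies, and tends to $1$ at infinity. The spectrum is unbounded, because $t\mapsto U_t$ is not norm continuous. Hence the maximal spectral type, although singular, is carried by no set of dimension less than one.

\begin{thm}\label{rate}
The typical flow has the following properties.
\begin{itemize}
\item[(i)] There are $C,\gamma>0$ such that, for all $F\in C^1(S)$ of mean zero, $F_1\in L^2$ and $\tau\ge2$,
\[
\frac1\tau\int_0^\tau|\langle U_tF,F_1\rangle|^2\,\ud t\le C\,\|F\|_{C^1}^2\|F_1\|_{L^2}^2\,(\log\tau)^{-\gamma}.
\]
\item[(ii)] There are smooth closed $1$-forms $\alpha_1,\dots,\alpha_{2g}$, representing a basis of $H^1(S;\R)$, with the following property. For almost every small $s\in\R^{2g}$, the flow of $X/(1+\sum_is_i\alpha_i(X))$, with its invariant area form, satisfies an estimate as in (i) with $\tau^{-\gamma}$ in place of $(\log\tau)^{-\gamma}$.
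\end{itemize}
\end{thm}

The exponent in (ii) must be less than $1$. Indeed, if these averages are $O(\tau^{-\gamma})$ for $F_1=F\neq0$ and some $\gamma\le1$, then $\sigma_F$ has finite energy of every order below $\gamma$. It then charges no set of dimension below $\gamma$, and Theorem \ref{main}(ii) gives $\gamma<1$. We do not decide whether the polynomial rate holds for \emph{every} smooth time change.

\subsection{Special flows under symmetric logarithmic roofs}

\paragraph{The base.}
Let $T$ be an interval exchange transformation (IET) of $I=[0,1)$, with $d\ge2$ intervals separated by the points $\beta_1<\dots<\beta_{d-1}$. By \emph{almost every} IET we mean every irreducible permutation and Lebesgue-almost every length vector.

Let $\cP_n$ be the partition of $I$ cut by the points $T^{-j}\beta_i$, $0\le j<n$, and let $\mesh(n)$ be the greatest length of its intervals. Let $\delta_n(x)$ be the distance from $x$ to the endpoints of its interval in $\cP_n$. Then $\delta_n(x)=\min_{0\le j<n}\delta_1(T^jx)$. We write $S_nf=\sum_{j=0}^{n-1}f\circ T^j$ and $S_{-n}f=-S_nf\circ T^{-n}$.

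When $T$ is realized as a return map on a closed surface of genus $g$, closing the return trajectories along $I$ gives $d$ loops. The periods of closed $1$-forms over these loops fill a subspace $H\subset\R^d$ of dimension $2g$, which depends only on the permutation \cite{Yo}. For $s\in\R^d$, we denote by $f+s$ the function equal to $f+s_i$ on the $i$-th interval.

\paragraph{The roof.}
\begin{defn}\label{roof}
A function $f$ with $\inf f>0$ has \emph{symmetric logarithmic singularities} if it is $C^2$ on $[0,1]\setminus\{\beta_1,\dots,\beta_{d-1}\}$ and
\[
f''(\beta_i\pm t)=C_i^\pm t^{-2}+O(t^{-1})\quad(t\downarrow0),\qquad C_i^\pm>0,\qquad \sum_iC_i^+=\sum_iC_i^-.
\]
\end{defn}

The \emph{special flow} moves points of $X_f=\{(x,t):0\le t<f(x)\}$ upwards at unit speed, with $(x,f(x))$ identified with $(Tx,0)$. It preserves $\ud x\,\ud t$. For $F$ of class $C^1$ in the interior of $X_f$, set
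\[
\|F\|_*=\sup|F|+\sup\delta_1(x)|\partial_xF(x,t)|+\Big(\int\xi^2\,\ud\sigma_F\Big)^{1/2}.
\]
Theorems \ref{main} and \ref{rate} are deduced in \S\ref{reduction} from the following statement.

\begin{thm}\label{special}
For almost every IET $T$ and every roof $f$ with symmetric logarithmic singularities, the special flow satisfies the conclusions of Theorem \ref{main} and Theorem \ref{rate}(i), with $\|F\|_*$ in place of $\|F\|_{C^1}$. If $g\ge2$, then for almost every $s\in H$ with $|s|_\infty\le\frac12\inf f$ the special flow under $f+s$ satisfies the polynomial estimate of Theorem \ref{rate}(ii).
\end{thm}

After rescaling time we assume $f\ge1$. Unless stated otherwise, positive constants $C,c$ and those implied by $O(\cdot)$ and $\asymp$ depend only on $T$ and $f$. They may change from line to line.

\subsection{Earlier work and methods}

\paragraph{Logarithmic roofs.}
Over rotations, weak mixing and singular spectrum for the symmetric logarithm are due to Fr\c{a}czek and Lema\'nczyk \cite{FL1}. Singularity in genus two with isomorphic saddles was proved in \cite{CFKU}, before the general case \cite{FKU}. See \cite{KOZ} and \cite{BU} for recent work on weak mixing and on disjointness of rescalings.

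\paragraph{Piecewise constant roofs.}
For typical translation flows, H\"older bounds on spectral measures were proved by Forni \cite{Fo2} and by Bufetov and Solomyak \cite{BS}. Avila, Forni and Safaee \cite{AFS} treated IETs. In that setting twisted sums are governed by products of $d\times d$ matrices. Under a logarithmic roof the phases vary along each interval and are unbounded, so this finite-dimensional description is lost.

\paragraph{The role of cancellations.}
The key idea of \cite{U2} is to compare an orbit with an arithmetic progression at all scales, using the contraction of positive Rauzy--Veech matrices. Each side of each singularity contributes a term of order $n\log n$ to $S_nf'$. Symmetry cancels these terms. At induction times with a well controlled past, the errors add up to $O(n)$, apart from the closest visits to the singularities. In \S\ref{cancel} we reprove this estimate in a form that records how often it holds.

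We then use it in three ways. In \S\S\ref{twisted}--\ref{timechanges} it shows that twisted iterates are bounded on a rescaled Sobolev space, so that a small gain at each scale can be iterated. In \S\ref{upper} it biases the spectral measures at a positive proportion of scales. In \S\ref{high} it shows that few parts of an orbit have the same shear, which forces orthogonality at high frequencies.

Several other ideas are borrowed. Convexity of $S_nf$ is the source of weak mixing in \cite{FL1,U1}. The iteration in \S\ref{twisted} follows the pattern of Lasota--Yorke inequalities and of Dolgopyat's method \cite{Do}. The counting in \S\ref{timechanges} is the Erd\H{o}s--Kahane argument, as used in \cite{BS}. In \S\ref{upper}, the combination of Veech's rigid towers \cite{Ve} with cancellations comes from \cite{FKU}, the weak limits come from \cite{FL2}, and the use of Riesz products to bound dimension is classical \cite{Pe}. The argument of \S\ref{high} is related to Tsujii's count of tangencies \cite{Ts} and to local entropy averages \cite{HS}.

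\section{Background on Rauzy--Veech induction}

\paragraph{A positive acceleration.}
We refer to \cite{Yo} for the induction and use the following facts from \cite[\S4]{AGY}. Each Rauzy diagram contains a loop $\gamma_*$, with strictly positive matrix $B_*$, for which the following holds. The path of almost every $T$ contains $\gamma_*\gamma_*$ infinitely often. Cut the path in the middle of each occurrence. Every piece after the first is $\gamma_*$ or has the form $\gamma_*\gamma\gamma_*$. At each cut, the normalized length vector lies in the projective image $\Delta_*$ of the simplex under $B_*^{\mathsf t}$. The passage from one cut to the next is a uniformly expanding Markov map of $\Delta_*$, with full branches and bounded distortion. Some positive power of the norm of the associated matrix is Lebesgue integrable.

Such a map has an ergodic invariant probability whose density is bounded above and below. Its natural extension is a two-sided shift whose measure is equivalent to the product of its past and future marginals.

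\paragraph{Towers.}
Let $I^{(0)}=I$ and let $I^{(k)}$ be the inducing interval at the $k$-th cut. Its subintervals $I^{(k)}_\alpha$, numbered from the left, have lengths $\lambda^{(k)}_\alpha$ and return times $h^{(k)}_\alpha$. The intervals $T^iI^{(k)}_\alpha$, $0\le i<h^{(k)}_\alpha$, are the \emph{floors} of level $k$ and partition $I$. A \emph{block} of level $k$ is an orbit segment running from the base to the top of one of these towers.

Let $B_k$ be the matrix for which $h^{(k+1)}=B_kh^{(k)}$ and $\lambda^{(k)}=B_k^{\mathsf t}\lambda^{(k+1)}$, and let $B^{(a,b)}=B_{b-1}\cdots B_a$. A block of level $b$ and type $\alpha$ visits each floor of level $a$ and type $\beta$ exactly $B^{(a,b)}_{\alpha\beta}$ times. The norm of a matrix is the sum of the absolute values of its entries.

Put $N_k=\sum_\alpha h_\alpha^{(k)}$ and $\ell_k=|I^{(k)}|$. The entries of $B_k$ are positive and their ratios are bounded independently of $k$. Therefore
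\begin{equation}\label{balance}
h^{(k)}_\alpha\asymp N_k,\qquad \lambda^{(k)}_\alpha\asymp\ell_k\asymp\frac1{N_k},\qquad \frac{N_{k+1}}{N_k},\ \frac{\ell_k}{\ell_{k+1}}\in[2,\|B_k\|].
\end{equation}
There is $\vartheta\in[2^{-1/3},1)$, depending only on $B_*$, such that
\begin{equation}\label{hilbert}
B^{(a,b)}_{\alpha\beta}=h^{(b)}_\alpha\lambda^{(a)}_\beta\big(1+O(\vartheta^{3(b-a)})\big),\qquad a\le b.
\end{equation}
For $a=b$ this follows from \eqref{balance}. For $a<b$ we argue as in \cite[\S4.1]{U2}. By uniform contraction of the Hilbert metric, the rows of $B^{(a,b)}$ are exponentially close in that metric to their positive combination $\lambda^{(a)}$. Pairing with $h^{(a)}$ identifies the factor of proportionality.

\paragraph{Good levels.}
The past at level $k$ is measured by
\[
\Theta_k=1+\sum_{m=0}^{k-1}\vartheta^{k-m}\log\|B_m\|.
\]
Call a non-negative sequence $(x_k)$ \emph{uniformly integrable} if $\limsup_n\frac1n\sum_{k\le n}x_k\one_{\{x_k>L\}}\to0$ as $L\to\infty$.

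\begin{lemma}\label{dioph}
For almost every $T$ the following hold.
\begin{itemize}
\item[(a)] $\log N_k=O(k)$, $\Theta_k=O(\log k)$, and $(\Theta_k)$ is uniformly integrable.
\item[(b)] There are levels $4\le k_1<k_2<\cdots$, called \emph{good}, such that $k_j=O(j)$, $\Theta_{k_j}=O(1)$, and $(\log\|B^{(k_j,k_{j+1})}\|)_j$ is uniformly integrable.
\item[(c)] For every non-empty open set $\mathcal U\subset\Delta_*$, the set of $j$ with $\lambda^{(k_j)}/\ell_{k_j}\in\mathcal U$ has positive lower density.
\item[(d)] If $g\ge2$, there is $\chi>0$ such that the second singular value of $B^{(0,k_j)}|_H$ is at least $e^{\chi j}$ for large $j$.
\end{itemize}
\end{lemma}

\begin{proof}
On the natural extension, the function $\widehat\Theta=1+\sum_{j\ge1}\vartheta^j\log\|B_{-j}\|$ is integrable and depends only on the past. For almost every $T$, lift its length vector at level $1$ to a generic point. The value of $\widehat\Theta$ at level $k$ is then $\Theta_k+O(\vartheta^k)$.

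Part (a) follows from the ergodic theorem and from the bound $\log\|B_k\|=O(\log k)$ given by Borel--Cantelli. Let the $k_j$ be the visits to a set $\{\widehat\Theta\le M\}$ of positive measure. The induced cocycle is log-integrable by Kac's formula, which gives (b). By the product structure, this set meets the future event $\mathcal U$ in positive measure. Applying the ergodic theorem for a countable base of open sets gives (c). Finally, the restriction to $H$ is the Kontsevich--Zorich cocycle, whose second Lyapunov exponent is positive for $g\ge2$ \cite{Fo1}. This gives (d).
\end{proof}

From now on $T$ is ergodic and satisfies Lemma \ref{dioph}.

\section{Birkhoff sums of derivatives at all scales}\label{cancel}

\subsection{Deviations}

\begin{lemma}\label{count}
Let $m\le k$, let $\mathcal O$ be an orbit segment of length $n\le N_k$, and let $Y\subset I$ be an interval with $|Y|\ge\ell_m$. Then
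\[
\big|\#(\mathcal O\cap Y)-n|Y|\big|\le C\vartheta^{k-m}N_k|Y|.
\]
\end{lemma}

\begin{proof}
Put $r=\lfloor(k-m)/3\rfloor$, $a=m+r$ and $b=k-r$. Approximate $Y$ from inside and outside by unions of floors of level $a$. This changes its length by at most $2\ell_a\le2^{1-r}|Y|$. Approximate $\mathcal O$ in the same way by unions of blocks of level $b$. This changes its length by at most $2N_b\le2^{1-r}N_k$. Now sum \eqref{hilbert} over the floors and blocks, and use $3(b-a)\ge k-m$ and $2^{-r}\le C\vartheta^{k-m}$.
\end{proof}

\subsection{Cancellations}

For an integer $N\ge1$, let $\Gamma(N)$ be the least number $\Gamma\ge1$ with these three properties:
\begin{itemize}
\item[(G1)] an orbit segment of length $N$ has at most $\Gamma$ points in any interval of length $1/N$;
\item[(G2)] $\mesh(N)\le\Gamma/N$;
\item[(G3)] $|S_nf'(x)|\le\Gamma\,(N+1/\delta_n(x))$ for all $1\le n\le N$ and all $x$ with $\delta_n(x)>0$.
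\end{itemize}
Apart from boundedly many points, the endpoints of $\cP_n$ lie on $d-1$ orbit segments of length $n$. The same holds for $T^n\cP_n$, so (G1) also counts these endpoints. Summing over intervals of length $1/N$ with the help of (G1), we get
\begin{equation}\label{crude}
S_Nf\le C\Gamma(N)\big(N+|\log\delta_N|\big),\qquad S_N|f''|\le C\Gamma(N)\big(N^2+\delta_N^{-2}\big).
\end{equation}

The next statement is our version of the estimates in \cite[\S4]{U2}.

\begin{prop}\label{key}
If $N_{k-1}\le N\le N_k$, then $\Gamma(N)\le Ce^{C\Theta_k}$.
\end{prop}

\begin{proof}
We may take $k$ large. By \eqref{balance}, $N_k/N_{k-3}\le e^{C\Theta_k}$. Lemma \ref{count} with $m=k$ gives (G1) with constant $CN_k/N$.

The segment $\{T^{-j}\beta_1\}_{0\le j<N}$ contains a block of level $k-2$, so it meets every floor of level $k-3$. Hence $\mesh(N)\le2\ell_{k-3}$, which gives (G2).

For (G3), fix $r_0>0$ smaller than half the length of each interval of $T$. By Definition \ref{roof},
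\[
f'(\beta_i\pm t)=\mp C_i^\pm/t+O(|\log t|),\qquad 0<t\le r_0.
\]
Consider the first $n\le N_k$ points of the orbit of $x$. Each interval of length $\ell_k$ contains $O(1)$ of them. Those within $\ell_k$ of some $\beta_i$ thus contribute $O(1/\delta_n(x))$ to $S_nf'(x)$. For the others, the bounded and logarithmic remainders sum to $O(N_k)$.

It remains to sum $1/t$ on each side of each $\beta_i$. Write $nt+E(t)$ for the number of orbit points within distance $t$ on that side. By Lemma \ref{count}, $|E(t)|\le C\vartheta^{k-m}N_kt$ for $\ell_m\le t\le\ell_{m-1}$. Integration by parts gives
\begin{align*}
\int_{\ell_k}^{r_0}\frac{\ud(nt+E(t))}{t}
&=n\log\frac{r_0}{\ell_k}+O\Big(N_k+N_k\sum_{m=1}^k\vartheta^{k-m}\log\frac{\ell_{m-1}}{\ell_m}\Big)\\
&=n\log\frac{r_0}{\ell_k}+O(\Theta_kN_k).
\end{align*}
The main term is the same on every side, and its total coefficient is $\sum C_i^--\sum C_i^+=0$. Therefore $|S_nf'(x)|\le C(\Theta_kN_k+1/\delta_n(x))$.
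\end{proof}

\begin{cor}\label{scales}
\begin{itemize}
\item[(a)] $\Gamma(N)\le C(\log N)^C$ for $N\ge2$.
\item[(b)] The \emph{good scales} $N_{k_j}$ satisfy $\Gamma(N_{k_j})\le C$ and $N_{k_j}\le e^{Cj}$.
\item[(c)] Fix $\epsilon>0$. The upper density of the set of $j$ such that $\Gamma(N)>K^\epsilon$ for some $N\in[K^j,K^{j+2}]$ tends to $0$ as $K\to\infty$.
\end{itemize}
\end{cor}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{dioph}. Let $K$ be large and let $j$ be as in (c). Some interval $[N_{k-1},N_k]$ with $\Theta_k\ge c\epsilon\log K$ meets $[K^j,K^{j+2}]$. Such a $k$ accounts for at most
\[
3+\frac{\log\|B_{k-1}\|}{\log K}\le\frac{C_\epsilon\Theta_k}{\log K}
\]
values of $j$. For $j\le J$, only levels $k\le CJ\log K$ occur. The uniform integrability of $(\Theta_k)$ gives (c).
\end{proof}

\subsection{Convexity}

\begin{lemma}\label{convex}
There is $n_0$ such that $S_nf''\ge c|J|^{-2}$ on every $J\in\cP_n$, for all $n\ge n_0$.
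\end{lemma}

\begin{proof}
Some $T^jJ$ with $0\le j<n$ has one of the $\beta_i$ as an endpoint. The corresponding term of $S_nf''$ is at least $c|J|^{-2}$ once $|J|$ is small. The other terms sum to at least $-Cn$, since $f''$ is bounded below. Finally $n\,\mesh(n)^2\to0$ by Corollary \ref{scales}(a).
\end{proof}

\section{Upper bounds on twisted Birkhoff sums}\label{twisted}

Fix $\xi\in\R$ and put $\Lambda=1+|\xi|$. On $L^2(I)$ consider the unitary operator $V$ and its averages,
\[
VG=e^{-i\xi f}\,G\circ T,\qquad A_n=\frac1n\sum_{j=0}^{n-1}V^j.
\]
We write $\|G\|$ for the $L^2$ norm and
\[
[G]^2=\iint_{I\times I}\frac{|G(x)-G(y)|^2}{|x-y|^{3/2}}\,\ud x\,\ud y,\qquad \|G\|_{1/4}^2=\|G\|^2+[G]^2.
\]
A subscript $Y$ restricts these integrals to an interval $Y$. If $\overline G$ is obtained by averaging $G$ over the intervals of a partition of mesh $r$, the definition gives
\begin{equation}\label{poincare}
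\|G-\overline G\|\le r^{1/4}[G].
\end{equation}
We also use the standard fractional Hardy inequality, valid for all intervals $Y$ and all $z\in\R$:
\begin{equation}\label{hardy}
\int_Y\frac{|G(x)|^2}{|x-z|^{1/2}}\,\ud x\le C\big([G]_Y^2+|Y|^{-1/2}\|G\|_Y^2\big).
\end{equation}

\subsection{Regularity and oscillation}

\begin{lemma}\label{LY}
If $N$ is a good scale, then $[A_NG]^2\le C\Lambda\,([G]^2+N^{1/2}\|G\|^2)$.
\end{lemma}

\begin{proof}
It suffices to prove the bound for $V^nG$ with $1\le n<N$. Put $w=N+1/\delta_n$ and $r=1/(2\Lambda w)$. If $|x-y|<r(x)$, then $x$ and $y$ lie in one interval of $\cP_n$, and (G3) gives
\[
|V^nG(x)-V^nG(y)|\le|G(T^nx)-G(T^ny)|+C\frac{|x-y|}{r(x)}|G(T^nx)|.
\]
Pairs with $|x-y|<r(y)$ are treated symmetrically. For all other pairs we bound the difference by $|G(T^nx)|+|G(T^ny)|$. Integrating,
\[
[V^nG]^2\le4[G]^2+C\int_I|G(T^nx)|^2r(x)^{-1/2}\,\ud x.
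\]
Now $\delta_n(x)$ is the distance from $T^nx$ to the endpoints of $T^n\cP_n$. By (G1), an interval of length $3/N$ contains $O(1)$ such endpoints. Change variables by $T^n$, divide $I$ into $N$ equal intervals, and apply \eqref{hardy} on each. The last integral is then at most $C\Lambda^{1/2}([G]^2+N^{1/2}\|G\|^2)$.
\end{proof}

\begin{lemma}\label{osc}
There is $c_1\in(0,1/4]$ such that, with $\rho(\xi)=(1+\xi^2)^{-c_1}$,
\[
|\langle V^nG,G\rangle|\le\rho(\xi)\|G\|^2+2\mesh(n)^{1/4}[G]\,\|G\|\qquad(n\ge n_0).
\]
\end{lemma}

\begin{proof}
We may assume $\xi>0$. We first show that
\begin{equation}\label{oscint}
\Big|\int_Je^{-i\xi S_nf}\Big|\le\rho(\xi)|J|,\qquad J\in\cP_n.
\end{equation}
Rescale $J$ to $(0,1)$. By Lemma \ref{convex}, $\xi S_nf$ becomes a function $\psi$ with $\psi''\ge a:=c\xi$. Van der Corput's lemma gives $|\int e^{i\psi}|\le Ca^{-1/2}$.

Next let $\epsilon=\min(1/2,a/256)$ and $\theta\in\R$, and consider the set where $\dist(\psi-\theta,2\pi\Z)\le\epsilon$. Traverse each of the at most two intervals of monotonicity in the direction in which $\psi$ increases. The first component of the set has length at most $2\sqrt{\epsilon/a}\le1/8$. Since $|\psi'|$ increases, each later component has at most $\epsilon/(\pi-\epsilon)<1/5$ times the length of the preceding gap. So the set has measure less than $1/2$, and $|\int e^{i\psi}|\le1-c\epsilon^2$. The two bounds give \eqref{oscint} for small $c_1$.

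Let $G^+$ and $G^-$ be the averages of $G$ over $\cP_n$ and $T^n\cP_n$. By \eqref{oscint} and Cauchy--Schwarz, $|\langle V^nG^-,G^+\rangle|\le\rho(\xi)\|G\|^2$. We conclude by \eqref{poincare}.
\end{proof}

\subsection{Iteration over good scales}

Let $0<\rho<1$. We call a good scale $p$ \emph{$\rho$-contracting} for $\xi$ if
\begin{equation}\label{contracting}
\|A_QG\|^2\le(\rho+2p/Q)\|G\|^2+C_1p^{-1/4}[G]\,\|G\|\qquad\text{for all $G$ and all $Q\ge p$.}
\end{equation}
Here $C_1$ is a fixed, sufficiently large constant. Let $\nu_G$ be the spectral measure of $G$ for $V$, viewed on $(-\pi,\pi]$.

\begin{lemma}\label{iterate}
Let $p_1<\dots<p_J$ be $\rho$-contracting scales. Let $L=\big\lceil C\log\frac{2\Lambda}{\rho(1-\rho)}\big\rceil$ with $C$ large enough. Then
\[
\nu_G\{|\theta|\le1/(2p_J)\}\le4\rho^{\frac12\lfloor J/(2L)\rfloor}\|G\|_{1/4}^2.
\]
\end{lemma}

\begin{proof}
Put $p_0=1$, so that $p_{j+1}\ge2p_j$ for all $j$. Let $t=2^{-L/4}$. For $i\le i_0:=\lfloor J/(2L)\rfloor$ define
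\[
Q_i=p_{2iL},\qquad G_0=G,\quad G_i=A_{Q_i}G_{i-1},\qquad a_i=\|G_i\|,\quad b_i=Q_i^{-1/4}[G_i].
\]
Inequality \eqref{contracting} with $p=p_{(2i-1)L}$ and Lemma \ref{LY} give
\[
a_i^2\le(\rho+2t^4)a_{i-1}^2+C_1t\,a_{i-1}b_{i-1},\qquad b_i^2\le C\Lambda(t^4b_{i-1}^2+a_{i-1}^2).
\]
Hence $E_i=a_i^2+tb_i^2$ satisfies $E_i\le(\rho+C\Lambda t^{1/2})E_{i-1}\le\rho^{1/2}E_{i-1}$, by the choice of $L$. Thus $\|G_{i_0}\|^2\le\rho^{i_0/2}\|G\|_{1/4}^2$.

The operator $A_Q$ has multiplier $D_Q(\theta)=Q^{-1}\sum_{j<Q}e^{ij\theta}$, and $|D_Q(\theta)|\ge1-Q|\theta|/2$. For $|\theta|\le1/(2p_J)$, the product of the $|D_{Q_i}(\theta)|$ is therefore at least $1/2$. The lemma follows.
\end{proof}

Since $|D_n(\theta)|\le\min(1,\pi/(n|\theta|))$, a dyadic decomposition shows, for $0<\gamma\le1/2$, that
\begin{equation}\label{dyadic}
\nu_G\{|\theta|\le t\}\le D^2t^{2\gamma}\ \text{ for all }t>0\quad\Longrightarrow\quad\|A_nG\|\le CDn^{-\gamma}\ \text{ for all }n.
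\end{equation}

\begin{prop}\label{sums}
For all $\xi$, $n$ and $G$,
\[
\|A_nG\|\le C\Lambda\,n^{-c\min(1,|\xi|^3)}\|G\|_{1/4}.
\]
For $\xi=0$ we also have $\|A_nG-\int G\|\le Cn^{-c}\|G\|_{1/4}$.
\end{prop}

\begin{proof}
Let $\xi\ne0$. The quantity $\|A_QG\|^2$ is a convex combination of the numbers $\langle V^nG,G\rangle$, $|n|<Q$, with weights at most $1/Q$. By Lemma \ref{osc} and (G2), every good scale $p\ge n_0$ is thus $\rho(\xi)$-contracting. Apply Lemma \ref{iterate} with $p_J\le e^{CJ}$ and $L\asymp\log(2+|\xi|+|\xi|^{-1})$. Since $L^{-1}\log(1/\rho(\xi))\ge c\min(1,|\xi|^3)$, we get
\[
\nu_G\{|\theta|\le t\}\le C\Lambda\,t^{c\min(1,|\xi|^3)}\|G\|_{1/4}^2,
\]
and \eqref{dyadic} applies.

Let $\xi=0$, $N_{k-1}\le n\le N_k$ and $m=\lfloor k/2\rfloor$. Average $G$ over intervals with lengths in $[\ell_m,2\ell_m]$. By \eqref{poincare} and Lemma \ref{count},
\[
\Big\|A_nG-\int G\Big\|\le C\ell_m^{1/4}[G]+C\|B_{k-1}\|\vartheta^{k/2}\|G\|.
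\]
Both coefficients are exponentially small in $k$, and $\log n\le Ck$.
\end{proof}

\subsection{From twisted sums to spectral measures}

\begin{lemma}\label{resolvent}
Suppose that $\|A_nG\|\le Dn^{-\gamma}\|G\|_{1/4}$ for all $n$ and $G$, where $D\ge1$ and $0\le\gamma\le1/2$. Then
\[
\sigma_F([\xi-r,\xi+r])\le CDr^\gamma\|F\|_*^2\qquad(0<r\le1).
\]
Moreover, $\sigma_F([-r,r])\le Cr^c\|F\|_*^2$ whenever $F$ has mean zero.
\end{lemma}

\begin{proof}
Normalize $\|F\|_*=1$. Put $z=r+i\xi$ and
\[
G(x)=\int_0^{f(x)}e^{-zt}F(x,t)\,\ud t,\qquad \Phi=\int_0^\infty e^{-zt}U_tF\,\ud t.
\]
We have $|G|\le f\le C\delta_1^{-1/8}$ and $|G'|\le|f'|+f/\delta_1\le C\delta_1^{-9/8}$. Splitting at $\delta_1=2|u|$ gives $\|G(\cdot+u)-G\|^2\le C|u|^{3/4}$. Hence $\|G\|_{1/4}\le C$, uniformly in $z$.

On the base, $\Phi(x,0)=\sum_{n\ge0}e^{-rS_nf(x)}V^nG(x)$. Summation by parts yields
\[
|\Phi(x,0)|\le r\sum_{n\ge1}e^{-cr(n-1)}f(T^{n-1}x)\,n|A_nG(x)|.
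\]
Also $|\Phi(x,t)|\le f(x)+|\Phi(Tx,0)|$. Since $f\in L^4$, H\"older's inequality gives
\[
\|\Phi\|_{L^1(X_f)}\le C+Cr\sum_{n\ge1}e^{-crn}n\|A_nG\|\le CDr^{\gamma-1}.
\]
By the spectral theorem and the bound $|\Phi|\le1/r$,
\[
\sigma_F([\xi-r,\xi+r])\le2r^2\|\Phi\|_{L^2}^2\le2r\|\Phi\|_{L^1}\le CDr^\gamma.
\]
If $\xi=0$ and $F$ has mean zero, then $\int G=O(r)$. Proposition \ref{sums} gives $\|A_nG\|\le C(n^{-c}+r)$, and the same computation applies.
\end{proof}

We will use the classical bound (see \cite{St})
\begin{equation}\label{strichartz}
\frac1\tau\int_0^\tau|\langle U_tF,F_1\rangle|^2\,\ud t\le C\|F_1\|^2\sup_\xi\sigma_F([\xi-1/\tau,\xi+1/\tau]).
\end{equation}
To obtain it, write the correlation as the Fourier transform of $u\,\sigma_F$ with $\|u\|_{L^2(\sigma_F)}\le\|F_1\|$, majorize $\one_{[0,\tau]}$ by a Gaussian, and apply Schur's test.

\begin{proof}[Proof of Theorems \ref{main}(i) and \ref{rate}(i) for special flows]
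Proposition \ref{sums} and Lemma \ref{resolvent} give Theorem \ref{main}(i) with an extra factor $\Lambda$. We also have $\sigma_F([\xi-r,\xi+r])\le C\Lambda^{-2}\|F\|_*^2$. Taking the geometric mean of the two bounds removes that factor.

Let $F$ have mean zero, let $r$ be small, and put $a=|\log r|^{-1/4}$. If $|\xi|\ge a$, the bound just proved is at most $Ce^{-c/a}\|F\|_*^2$. If $|\xi|<a$, we use $\sigma_F([-2a,2a])\le Ca^c\|F\|_*^2$. Now \eqref{strichartz} gives Theorem \ref{rate}(i).
\end{proof}

\section{Small frequencies and time changes}\label{timechanges}

Assume $g\ge2$, and replace $f$ by $f+s$ with $s\in H$ and $|s|_\infty\le1/2$. The derivative of the roof is unchanged, so the preceding estimates hold uniformly in $s$. Convexity gives little gain when $\xi$ is small. For such $\xi$ we use the return times instead.

Let $t^j(s)\in\R^d$ be the vector of flow return times of the midpoints of the intervals $I^{(k_j)}_\alpha$. Put $Z_j=B^{(k_j,k_{j+1})}$. Then
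\begin{equation}\label{pseudo}
t^j(s)=t^j(0)+B^{(0,k_j)}s,\qquad |t^{j+1}(s)-Z_jt^j(s)|_\infty\le C\|Z_j\|^2.
\end{equation}
To check the inequality, split the block of a midpoint of level $k_{j+1}$ into at most $\|Z_j\|$ blocks of level $k_j$. Each starts at distance at least $c\ell_{k_j}/\|Z_j\|$ from the endpoints of its base interval. By (G3), its return time differs from that of the midpoint by $O(\|Z_j\|)$.

Given $0<\epsilon<1$, call $j$ \emph{resonant} for $(s,\xi)$ if $\xi t^j(s)$ is at distance less than $\epsilon$ from $2\pi\Z^d$ in the supremum norm.

\begin{lemma}\label{nonres}
There is $c>0$ such that, if $|\xi|\le c\epsilon$ and $j$ is not resonant, then $N_{k_j}$ is $(1-c\epsilon^2)$-contracting.
\end{lemma}

\begin{proof}
Write $k=k_j$ and $p=N_k$. Choose $\alpha$ with $\dist(\xi t^j_\alpha(s),2\pi\Z)\ge\epsilon$. Let $n=h^{(k)}_\alpha$, let $Y$ be the middle half of $I^{(k)}_\alpha$, and put $E=\bigcup_{0\le i<h_1^{(k-1)}}T^iY$.

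By positivity, $I^{(k)}\subset I_1^{(k-1)}$. So for $x=T^iy\in E$, the points $x$ and $T^nx$ lie in the same floor of level $k-1$. Moreover
\[
S_n(f+s)(x)=S_n(f+s)(y)+S_if(T^ny)-S_if(y)=t^j_\alpha(s)+O(1).
\]
Here we used (G3) and the fact that $y$ and $T^ny$ are at distance at least $c\ell_k$ from the endpoints of $I^{(k)}$.

Every floor of level $k-2$ contains one of the intervals $T^iY$, and $|Y|\ge c\ell_{k-2}$ because $k$ is good. If $\overline G$ is the average of $G$ over these floors, integration over $E$ therefore gives $\|V^n\overline G-\overline G\|\ge c\epsilon\|\overline G\|$. By \eqref{poincare},
\[
\|V^nG-G\|^2\ge c\epsilon^2\|G\|^2-Cp^{-1/4}[G]\,\|G\|.
\]
The numbers $u=|D_Q(\theta)|$ and $v=|e^{in\theta}-1|/2$ lie in $[0,1]$ and satisfy $uv\le n/Q$. Thus $u^2+v^2\le1+(p/Q)^2$, and
\[
\|A_QG\|^2\le\big(1+(p/Q)^2\big)\|G\|^2-\tfrac14\|V^nG-G\|^2.
\]
This proves \eqref{contracting}.
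\end{proof}

\begin{lemma}\label{EK}
There are $b,\epsilon,\xi_0>0$ such that, for almost every $s$ and all large $J$, every $\xi$ with $e^{-bJ}\le|\xi|\le\xi_0$ has more than $bJ$ non-resonant indices $j\le J$.
\end{lemma}

\begin{proof}
Let $K_j\in\Z^d$ be nearest to $\xi t^j(s)/2\pi$, where $|\xi|\le1$. There are $O(1)$ possibilities for $K_1$. By \eqref{pseudo}, given $K_j$ there are at most $\|Z_j\|^C$ possibilities for $K_{j+1}$. Given $L$, take $\epsilon$ and $\xi_0$ smaller than $c/L^2$. Then \eqref{pseudo} forces $K_{j+1}=Z_jK_j$ whenever $\|Z_j\|\le L$ and both $j$ and $j+1$ are resonant.

Consider all pairs $(s,\xi)$ that violate the conclusion for a given $J$. The logarithm of the number of vectors $K_J$ they produce is at most
\[
C+\log\sum_{i\le bJ}\binom Ji+CbJ\log L+C\sum_{j<J,\ \|Z_j\|>L}\log\|Z_j\|.
\]
By Lemma \ref{dioph}(b), we can choose $L$ and then $b\le\chi/4$ so that this is at most $\chi J/4$ for large $J$.

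Fix $K_J$. By Lemma \ref{dioph}(d), there is a unit vector $v\perp K_J$ such that the functional $s\mapsto\langle v,B^{(0,k_J)}s\rangle$ has norm at least $e^{\chi J}$ on $H$. Since $|\langle v,t^J(s)\rangle|\le Ce^{bJ}$, the parameter $s$ lies in a slab of width $Ce^{(b-\chi)J}$. The exceptional parameters thus have measure $O(e^{-\chi J/2})$, and Borel--Cantelli applies.
\end{proof}

\begin{proof}[Proof of the polynomial estimate in Theorem \ref{special}]
Decrease $\xi_0$ so that Lemma \ref{nonres} applies, and fix $s$ as in Lemma \ref{EK}. Constants may now depend on $s$. For $0<|\xi|\le\xi_0$, Lemma \ref{iterate} gives
\[
\nu_G\{|\theta|\le1/(2N_{k_J})\}\le C|\xi|^{-1}e^{-cJ}\|G\|_{1/4}^2\qquad\text{for all }J.
\]
Here we take $c\le b$, so that the bound is trivial when $|\xi|<e^{-bJ}$. By \eqref{dyadic} and Lemma \ref{resolvent}, $\sigma_F([\xi-r,\xi+r])\le C|\xi|^{-1}r^\gamma\|F\|_*^2$, with $\gamma>0$ independent of $\xi$.

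Use this bound for $r^{\gamma/2}\le|\xi|\le\xi_0$, Theorem \ref{main}(i) for larger $|\xi|$, and the last part of Lemma \ref{resolvent} for smaller $|\xi|$. For $F$ of mean zero we obtain $\sup_\xi\sigma_F([\xi-r,\xi+r])\le Cr^c\|F\|_*^2$. We conclude by \eqref{strichartz}.
\end{proof}

\section{Rigidity sets and the upper bound on dimension}\label{upper}

We now prove Theorem \ref{main}(ii) for special flows. Fix $R>0$.

\subsection{Construction of rigidity sets}

Let $\epsilon>0$ be small. By Lemma \ref{dioph}(c), a positive proportion of the good levels $k$ satisfy $\lambda^{(k)}=B_*^{\mathsf t}\lambda'$ with $\lambda'_1>(1-\epsilon)\sum_\alpha\lambda'_\alpha$. In this section $k$ runs over the large levels of this kind.

Continue the induction from level $k$ along $\gamma_*$. Let $Y$ be the first interval of the resulting exchange and let $q$ be its return time. With constants independent of $\epsilon$, we have
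\[
N_k\le q\le CN_k,\qquad 1-C\epsilon\le q|Y|\le1,
\]
and $T^q$ translates $Y$ by some $\Delta$ with $|\Delta|\le2\epsilon|Y|$. Apply (G3) to boundedly many segments of length at most $N_k$. Together with (G2) and Lemma \ref{convex}, this gives on $Y$
\begin{equation}\label{onY}
|S_if'(y)|\le\frac C{\dist(y,\partial Y)}\quad(i\le q),\qquad S_qf''\ge c|Y|^{-2}.
\end{equation}

Let $\tau_k$ be the value of $S_qf$ at the midpoint of $Y$. By \eqref{crude}, $\tau_k\asymp N_k$. Rescale $Y$ to $(0,1)$, so that $S_qf-\tau_k$ becomes a function $\psi_k$. It belongs to the class $\mathcal K$ of functions $\psi$ such that
\[
\psi(1/2)=0,\qquad \psi(u)-cu^2/2\ \text{ is convex},\qquad|\psi'(u)|\le C/\min(u,1-u)\ \text{ a.e.}
\]
This class is independent of $\epsilon$ and compact for locally uniform convergence.

\begin{lemma}\label{nonzero}
There is $c_0>0$ such that $|\int_0^1e^{-i\xi\psi}|\ge c_0$ for all $\psi\in\mathcal K$ and $|\xi|\le R$.
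\end{lemma}

\begin{proof}
By compactness and conjugation, it suffices to show that the integral is non-zero for $\xi>0$. The length of $\{\psi\le\inf\psi+t\}$ is a concave function of $t\ge0$ that vanishes at $0$. It is strictly concave until it reaches $1$. So $\psi-\inf\psi$ has a non-increasing density $p$ on $(0,\infty)$, strictly decreasing where it is positive. Pairing consecutive half-periods gives $\int_0^\infty\sin(\xi t)p(t)\,\ud t>0$.
\end{proof}

Let $Y^\circ$ be the set of points of $Y$ at distance at least $\sqrt\epsilon\,|Y|$ from $\partial Y$. Put
\[
E_k=\bigcup_{0\le i<q}T^iY^\circ,\qquad \Psi_k=S_qf-\tau_k,\qquad P_k(\xi)=\int_{E_k}e^{-i\xi\Psi_k(x)}\,\ud x.
\]
Then $|E_k|\ge1-C\sqrt\epsilon$. For $x=T^iy\in E_k$ we have $T^qx=x+\Delta$, and \eqref{onY} gives
\[
\Psi_k(x)-\Psi_k(y)=S_if(y+\Delta)-S_if(y)=O(\sqrt\epsilon).
\]
Thus $P_k(\xi)=\int_0^1e^{-i\xi\psi_k}+O((1+R)\sqrt\epsilon)$ on $[-R,R]$. We now fix $\epsilon$ so small that
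\begin{equation}\label{choice}
|P_k|\ge3c_0/4\ \text{ on }[-R,R],\qquad(1-|E_k|)^{1/2}\le c_0/4.
\end{equation}
For this $\epsilon$, the functions $\Psi_k$ are uniformly bounded on the sets $E_k$.

\begin{lemma}\label{weak}
For every $F\in L^2(X_f)$,
\[
\limsup_k\Big|\langle U_{\tau_k}F,F\rangle-\int P_k\,\ud\sigma_F\Big|\le\frac{c_0}4\|F\|^2.
\]
\end{lemma}

\begin{proof}
By density, take $F$ continuous with compact support in the interior of $X_f$. Pass to a subsequence along which the images under $\Psi_k$ of Lebesgue measure on $E_k$ converge to a measure $\mathsf m$.

We have $|E_k\triangle T^{-1}E_k|\to0$. On $E_k$, the difference $\Psi_k\circ T-\Psi_k=f(\cdot+\Delta)-f$ tends to $0$ in measure. So for continuous $u$, every weak limit of $\one_{E_k}u(\Psi_k)$ is $T$-invariant. By ergodicity it equals $\int u\,\ud\mathsf m$.

For $x\in E_k$ we have $\varphi_{\tau_k}(x,t)=\varphi_{t-\Psi_k(x)}(x+\Delta,0)$, and $\Delta\to0$. By dominated convergence, the part of $\langle U_{\tau_k}F,F\rangle$ coming from points above $E_k$ is
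\[
\int_{E_k}\Omega(x,\Psi_k(x))\,\ud x+o(1),\qquad\text{where}\quad\Omega(x,v)=\int_0^{f(x)}U_{-v}F(x,t)\overline{F(x,t)}\,\ud t.
\]
The function $\Omega$ is bounded, and continuous in $v$ uniformly in $x$. By the previous paragraph this part converges to $\int\langle U_{-v}F,F\rangle\,\ud\mathsf m(v)=\lim_k\int P_k\,\ud\sigma_F$.

By Cauchy--Schwarz and the case $u=1$, the remaining part has modulus at most $(1-|E_k|)^{1/2}\|F\|^2+o(1)$. Now use \eqref{choice}.
\end{proof}

\subsection{A set of small dimension carrying the spectrum}

\begin{proof}[Proof of Theorem \ref{main}(ii) for special flows]
Constants may now depend on $R$. Keep one level out of every fixed number and renumber, so that $\tau_1\ge2$, $\tau_{j+1}\ge3\tau_j$ and $\tau_j\le e^{Cj}$.

The functions $P_j$ are uniformly Lipschitz. Divide $[-R,R]$ into finitely many intervals $W$ on which each $P_j$ varies by at most $c_0/4$. Fix $W$, and let $\theta_j$ be the argument of $P_j$ at its centre. If $\sigma_F$ is carried by $W$, then \eqref{choice} and Lemma \ref{weak} give
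\begin{equation}\label{bias}
\liminf_j\int\cos(\tau_j\xi-\theta_j)\,\ud\sigma_F(\xi)\ge\frac{c_0}4\|F\|^2.
\end{equation}
Define
\[
Z=\Big\{\xi\in W:\ \limsup_J\frac1J\sum_{j\le J}\cos(\tau_j\xi-\theta_j)\ge\frac{c_0}4\Big\}.
\]
A non-zero $F$ whose spectral measure is carried by $W\setminus Z$ would contradict \eqref{bias}, by Fatou's lemma. So the spectral projection of $W\setminus Z$ vanishes.

To bound the dimension of $Z$, put $a=c_0/10$ and $\Pi_J(\xi)=\prod_{j\le J}(1+a\cos(\tau_j\xi-\theta_j))$. The constant term of $\Pi_J$ is $1$, and all its other frequencies have modulus at least $1$. Integrate $\Pi_J$ against a majorant of $\one_{[-R-1,R+1]}$ whose Fourier transform is supported in $(-1,1)$. This gives $\int_{-R-1}^{R+1}\Pi_J\le C$.

Since $\log(1+ax)\ge ax-a^2$ for $|x|\le1$, each $\xi\in Z$ satisfies $\Pi_J(\xi)\ge e^{a^2J}$ for infinitely many $J$. The function $\log\Pi_J$ is $\tau_J$-Lipschitz. Hence $W\cap\{\Pi_J\ge e^{a^2J}\}$ is covered by $C\tau_Je^{-a^2J}$ intervals of length $1/\tau_J$. For small $\kappa>0$ the series $\sum_J\tau_J^\kappa e^{-a^2J}$ converges, so $Z$ has dimension at most $1-\kappa$.
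\end{proof}

\section{High frequencies and the lower bound on dimension}\label{high}

We prove Theorem \ref{main}(iii) for special flows. At a large frequency $R$, moving the initial point by $u$ multiplies the contribution of the $n$-th return by nearly $e^{-iRuS_nf'}$. After averaging over $u$, only parts of the orbit with nearly equal values of $S_nf'$ interact.

Fix $0<\eta<1/3$, put $\epsilon=\eta/8$, and let $K$ be a large integer. Call $j$ \emph{regular} if $\Gamma\le K^\epsilon$ on $[K^j,K^{j+2}]$. Dependence of constants on $K$ is shown by a subscript. Translations of $I$ are taken modulo one.

\subsection{Parts of an orbit with the same shear}

\begin{lemma}\label{mult}
Let $j$ be large and regular, and let $N=K^j$. Let $\mathfrak m(x)$ be the number of integers $q$ with $|q|\le K$ such that $|S_nf'(x)|\le N$ for some $n\in[qN,(q+1)N)$. Then the mean of $\mathfrak m$ on any interval of length $1/N$ is at most $CK^{6\epsilon}\log K$.
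\end{lemma}

\begin{proof}
Let $1\le q\le K$ and $J\in\cP_{(q+1)N}$. Then $|J|\le K^\epsilon/N$. By (G1), there are at most $CK^{2\epsilon}$ times $n\in[qN,(q+1)N)$ at which $T^nJ$ comes within $1/N$ of an endpoint of $\cP_1$. Between these times, (G3) shows that $S_nf'(x)$ changes by at most $2K^\epsilon N$, for every $x\in J$.

The points of $J$ for which $q$ is counted therefore lie in $CK^{2\epsilon}$ sets of the form $\{|S_nf'|\le3K^\epsilon N\}$, with $qN\le n\le(q+1)N$. By (G2) and Lemma \ref{convex}, $S_nf''\ge cK^{-2\epsilon}(qN)^2$ on $J$. So each of these sets has length at most $CK^{3\epsilon}/(q^2N)$.

By (G1), at most $CqK^\epsilon$ intervals $J$ meet a given interval of length $1/N$. Thus $q$ contributes at most $CK^{6\epsilon}/q$ to the mean. The same argument, applied to the continuity intervals of the negative iterates, treats $q\le-2$. The values $q=0,-1$ contribute at most $2$.
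\end{proof}

\subsection{Finite pieces of trajectories}

Fix a $C^1$ function $F$ with compact support in the interior of $X_f$ and $|F|\le1$. Extend it by zero to $\R^2$ and write $\sigma=\sigma_F$. The values of $F$ along $n$ returns form the function
\[
z_{n,x}(t)=\sum_{i=0}^{n-1}F\big(T^ix,t-S_if(x)\big),
\]
which is supported in $[0,S_nf(x)]$ and bounded by $1$.

A Schwartz function $b(\xi)$ has \emph{type $\tau$} if its Fourier transform is supported in $[-\tau,\tau]$. The Fourier multiplier $b(D)$ then enlarges supports by at most $\tau$ on each side. We put $\|z\|_b=\|b(D)z\|_{L^2(\R)}$.

\begin{lemma}\label{windows}
If $b$ has type $\tau\le n$ and $|b|\le1$, then
\[
\frac1n\int_I\|z_{n,x}\|_b^2\,\ud x=\int|b|^2\,\ud\sigma+O(\tau/n),\qquad\int|b|^2\,\ud\sigma\le\frac3n\int_I\|z_{n,x}\|_b^2\,\ud x.
\]
\end{lemma}

\begin{proof}
Let $F_b$ be obtained by applying $b(D)$ to $F$ along each full trajectory. Then
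\[
\int|b|^2\,\ud\sigma=\|F_b\|^2=\frac1n\int_I\int_0^{S_nf(x)}|F_b(\varphi_t(x,0))|^2\,\ud t\,\ud x.
\]
The functions $F_b(\varphi_t(x,0))\one_{[0,S_nf(x)]}(t)$ and $b(D)z_{n,x}(t)$ agree except within $\tau$ of the two ends. There, both depend only on values of $F$ within $2\tau$ of the ends. Since $b(D)$ is a contraction, both have squared $L^2$ norm $O(\tau)$ there. This proves the first formula.

Next split $z_{Jn,x}$ into $J$ pieces of $n$ returns. Each piece occupies a time interval of length at least $n$. After applying $b(D)$, their supports overlap at most three times. Integrate in $x$, apply the first formula to $Jn$, and let $J\to\infty$.
\end{proof}

\begin{lemma}\label{sieve}
Suppose that $\int_W|\psi|^2\le a/N$ for every interval $W$ of length $1/N$. If $z$ is supported in a union of $r$ intervals of length $N$, then $\|z\|_\psi^2\le Cra\|z\|^2$.
\end{lemma}

\begin{proof}
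This is the large sieve inequality. By Cauchy--Schwarz and translation, it suffices to treat $z$ supported in $[0,N]$. Partition $\R$ into intervals $W$ of length $1/N$. Sum the bounds
\[
\sup_W|\hat z|^2\le2N\int_W|\hat z|^2+\frac2N\int_W|\hat z'|^2
\]
and use $\|\hat z'\|\le N\|\hat z\|$.
\end{proof}

\subsection{Non-concentration at one scale}

Divide $[R,R+1)$ into $K^j$ equal intervals, said to be of \emph{generation $j$}. An interval $W$ of generation $j+1$ with parent $W'$ is \emph{heavy} if $\sigma(W)>K^{\eta-1}\sigma(W')$. Let $H_j$ be the union of the heavy intervals. It occupies at most a fraction $K^{-\eta}$ of the length of each interval of generation $j$. Put $m=\lceil\sqrt j\rceil$.

\begin{prop}\label{heavy}
For all sufficiently large $K$ there is $R_0$, independent of $F$, with the following property. For almost every $R\ge R_0$, every large regular $j$, and every union $A$ of intervals of generation $j-3m$,
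\[
\sigma(H_j\cap A)\le\frac\eta{20}\,\sigma(A)+\mathcal E_j.
\]
Here and below $\mathcal E_j$ denotes a quantity $O(e^{-c\sqrt j})$, with constants that may depend on $F$, $K$ and $R$ but not on $A$.
\end{prop}

\begin{proof}
We use the scales $N=K^j$, $n=K^{-m}N$ and $\tau=K^{-2m}N$.

\smallskip\noindent\emph{Step 1: smoothing.}
Let $\kappa\ge0$ have type $1$ and integral $1$, and put $b=\one_A*\tau\kappa(\tau\,\cdot)$. Then $0\le b\le1$, $b$ has type $\tau$, and
\[
|b-\one_A|^2(\xi)\le C\big(1+\tau\dist(\xi,R+K^{3m-j}\Z)\big)^{-2}.
\]
The right side has mean $O(K^{-m})$ as $R$ ranges over a unit interval. By Markov's inequality and Borel--Cantelli, for almost every $R$ we have
\begin{equation}\label{smooth}
\int|b-\one_A|^2\,\ud\sigma=\mathcal E_j.
\end{equation}
Since $A\subset[R,R+1]$, we also have $(1+|\xi-R|)\,b(\xi)\le3b(\xi)+C/\tau$.

Place a rescaled copy of a fixed non-negative function of type $1/2$ on each heavy interval, and sum. This gives a function $\psi$ of type $KN/2$ with $\one_{H_j}\le\psi\le C$, which satisfies the hypothesis of Lemma \ref{sieve} with $a=CK^{-\eta}$. By \eqref{smooth} and Lemma \ref{windows},
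\begin{equation}\label{start}
\sigma(H_j\cap A)\le\frac C{KN}\int_I\int_0^{2\pi}\|z_{KN,x+u}\|_{\psi b}^2\,\ud\theta\,\ud x+\mathcal E_j,\qquad u=\frac\theta{RN}.
\end{equation}

\smallskip\noindent\emph{Step 2: short pieces hardly move.}
We claim that
\begin{equation}\label{short}
\frac1n\int_I\|z_{n,x+u}-z_{n,x}\|^2\,\ud x=\mathcal E_j\qquad\text{uniformly for }|u|\le1/N.
\end{equation}
If $\delta_n(x)\ge K^{-m/2}/n$, differentiation in $x$ and (G3) give $\sup_t|z_{n,x+u}-z_{n,x}|\le C_F\Gamma(n)K^{-m/2}$. This is $\mathcal E_j$ by Corollary \ref{scales}(a). The other points $x$ form a set of measure $O(K^{-m/2})$. Since $S_nf/n$ is bounded in $L^2$, Cauchy--Schwarz proves \eqref{short}.

\smallskip\noindent\emph{Step 3: orthogonality.}
Call $x$ \emph{safe} if $\delta_{KN}(x)\ge1/(K^2N)$. For safe $x$ and $0\le i<KN/n$, put
\[
x_i=T^{in}x,\qquad v_i=z_{n,x_i}(\,\cdot-S_{in}f(x)),\qquad L_i=S_{in}f'(x)/N.
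\]
To avoid confusion with the index, we write $\mathrm i$ for the imaginary unit in this step. If $R$ is large in terms of $K$, then (G3) and \eqref{crude} give
\[
\Delta_i:=S_{in}f(x+u)-S_{in}f(x)=\theta L_i/R+O_K(R^{-2}),\qquad L_i=O_K(1).
\]
Consequently $|e^{-\mathrm i\xi\Delta_i}-e^{-\mathrm i\theta L_i}|\le C_K(1+|\xi-R|)/R$.

The function $z_{KN,x+u}$ is the sum of the pieces $z_{n,x_i+u}(\,\cdot-S_{in}f(x)-\Delta_i)$. Replace each piece first by $v_i(\,\cdot-\Delta_i)$ and then by $e^{-\mathrm i\theta L_i}v_i$. At each replacement the errors have supports with bounded overlap, even after applying $b(D)$. Since $\psi$ is bounded,
\begin{equation}\label{replace}
\Big\|z_{KN,x+u}-\sum_ie^{-\mathrm i\theta L_i}v_i\Big\|_{\psi b}^2
\le C\sum_i\|z_{n,x_i+u}-z_{n,x_i}\|^2+\frac{C_K}{R^2}\sum_i\big(\|v_i\|_b^2+\tau^{-2}\|v_i\|^2\big).
\end{equation}

Write $L_i=a_i+r_i$ with $a_i\in\Z$ and $0\le r_i<1$. Expand $e^{-\mathrm i\theta r_i}$ in a power series and use Parseval's identity in $\theta$. This gives
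\[
\int_0^{2\pi}\Big\|\sum_ie^{-\mathrm i\theta L_i}v_i\Big\|_{\psi b}^2\ud\theta\le C\sup_{l\ge0}\sum_{a\in\Z}\Big\|\sum_{i:\,a_i=a}r_i^lv_i\Big\|_{\psi b}^2.
\]
Divide the $KN$ returns into $K$ consecutive groups of $N$. By \eqref{crude}, each group lasts for a time at most $CK^\epsilon N$. If $a_{i'}=a_i$, then $|S_{(i'-i)n}f'(x_i)|\le N$. So the indices $i'$ with $a_{i'}=a_i$ occur in at most $2\mathfrak m(x_i)$ groups. Applying Lemma \ref{sieve} to $b(D)\sum_{a_i=a}r_i^lv_i$ for each $a$, we obtain
\begin{equation}\label{orth}
\int_0^{2\pi}\Big\|\sum_ie^{-\mathrm i\theta L_i}v_i\Big\|_{\psi b}^2\ud\theta\le CK^{\epsilon-\eta}\sum_i\mathfrak m(x_i)\|z_{n,x_i}\|_b^2.
\end{equation}

\smallskip\noindent\emph{Step 4: integration.}
If $x$ is not safe, we use only $\|z_{KN,x+u}\|_{\psi b}^2\le C\sum_i\|z_{n,T^{in}(x+u)}\|_b^2$. In this case all the points $T^{in}(x+u)$ belong to
\[
\mathcal N=\big\{y:\ \delta_1(T^ly)\le2/(K^2N)\text{ for some }|l|\le KN\big\}.
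\]
The set $\mathcal N$ lies within $2/(K^2N)$ of the endpoints of $\cP_{KN+1}$ and $T^{KN}\cP_{KN}$. By (G1), it occupies at most a fraction $CK^{\epsilon-1}$ of any interval of length $1/N$.

Combine this with \eqref{start}--\eqref{orth} and use the invariance of Lebesgue measure under $T$. We get
\[
\sigma(H_j\cap A)\le\frac Cn\int_Iw(x)\|z_{n,x}\|_b^2\,\ud x+\mathcal E_j,\qquad w=K^{\epsilon-\eta}\mathfrak m+\one_{\mathcal N}+C_KR^{-2}.
\]
We have $w\le C_K$. By Lemma \ref{mult}, the mean of $w$ on any interval of length $1/N$ is at most $\overline w=CK^{-\epsilon}\log K+C_KR^{-2}$.

Now average the inequality $\|z_{n,x}\|_b^2\le2\|z_{n,x+u}\|_b^2+2\|z_{n,x+u}-z_{n,x}\|^2$ over $0\le u\le1/N$. By \eqref{short}, Lemma \ref{windows} and \eqref{smooth},
\[
\sigma(H_j\cap A)\le\frac{C\overline w}n\int_I\|z_{n,x}\|_b^2\,\ud x+\mathcal E_j\le C\overline w\,\sigma(A)+\mathcal E_j.
\]
The coefficient $C\overline w$ does not depend on $F$. It is less than $\eta/20$ if first $K$ and then $R_0$ are chosen large.
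\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}(iii) for special flows]
By Corollary \ref{scales}(c), we may also choose $K$ so that the irregular $j$ have upper density less than $\eta$. Fix $R$ as in Proposition \ref{heavy}.

Let $J$ be large and $r=\lceil\log J\rceil$. Consider regular indices $\sqrt J\le j_1<\dots<j_r<J$ with gaps at least $4\sqrt J$. Repeated use of Proposition \ref{heavy} gives
\[
\sigma(H_{j_1}\cap\dots\cap H_{j_r})\le(\eta/20)^r\sigma(\R)+O(e^{-cJ^{1/4}}).
\]
There are at most $J^r/r!$ such tuples. A point that belongs to $H_j$ for at least $\eta J$ regular indices $j<J$ lies in at least $(\eta J/2)^r/r!$ of these intersections. The set of such points therefore has $\sigma$-measure
\[
O\big(10^{-r}+(2/\eta)^re^{-cJ^{1/4}}\big),
\]
which is summable in $J$.

Hence, for $\sigma$-almost every $\xi\in[R,R+1)$ and all large $J$, we have $\xi\notin H_j$ for at least $(1-2\eta)J$ indices $j<J$. The interval of generation $J$ containing $\xi$ then has measure at most $K^{-(1-\eta)(1-2\eta)J}\sigma(\R)$. By the mass distribution principle, $\sigma$ gives zero mass to subsets of $[R,R+1)$ of dimension less than $1-3\eta$.

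Countably many admissible intervals $[R,R+1)$ cover $[R_0+1,\infty)$, and complex conjugation treats negative frequencies. The functions $F$ considered are dense in $L^2$ and $R_0$ does not depend on $F$. So the corresponding spectral projections vanish. As $\eta$ was arbitrary, this proves (iii) and completes the proof of Theorem \ref{special}.
\end{proof}

\section{Reduction to special flows}\label{reduction}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rate}]
We use the representation of \cite[\S5]{U2}. On a transverse arc, mark the first intersections of two outgoing separatrices, and let $I$ be the subarc between them. Parametrize $I$ proportionally to $\int\omega$. The return map is an irreducible IET of $d=4g-3$ intervals. Its break points $\beta_i$ are the points that flow into a saddle before returning. The return time $f$ is smooth elsewhere, including at $0$ and $1$.

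The lengths are the normalized periods of $\omega$ over a basis of $H_1(S,\Sigma;\Z)$. There are countably many such bases, so a property of almost every IET holds for the typical flow. It remains to verify Definition \ref{roof} and the inequality $\|F\|_*\le C\|F\|_{C^1}$.

In a sector of a saddle, choose Morse coordinates $u,v>0$ in which the trajectories are $uv=h$ and $\dot u=u/\varrho(u,v)$, with $\varrho$ smooth and positive. The parameter $h$ is proportional to $|x-\beta_i|$. The passage time from $v=a$ to $u=a$ is
\[
\int_{h/a}^a\varrho(u,h/u)\,\frac{\ud u}u.
\]
Write $\varrho=\varrho(0,0)+u\varrho_1(u)+v\varrho_2(v)+uv\varrho_3(u,v)$ with smooth $\varrho_i$. The first three terms contribute $-\varrho(0,0)\log h$ plus a smooth function. The last contributes $hQ(h)$, where $Q=O(|\log h|)$, $Q'=O(1/h)$ and $Q''=O(1/h^2)$. The time spent outside the chart is smooth in $h\ge0$. So $f$ has the form in Definition \ref{roof}, with $C_i^+=C_i^-=\varrho(0,0)$.

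The time needed to reach a given abscissa $u$ has $h$-derivative $O(1/h)$. At a fixed time, therefore, $\partial_hu=O(u/h)$ and $\partial_hv=O(1/u)=O(1/h)$. The exit point is smooth in $h$, and the exit time has derivative $O(1/h)$. It follows that $|\partial_x\varphi_t(x)|\le C/\delta_1(x)$ for $0\le t\le f(x)$. Together with $\int\xi^2\,\ud\sigma_F=\|XF\|^2$, this gives $\|F\|_*\le C\|F\|_{C^1}$. Theorem \ref{special} now yields Theorem \ref{main} and Theorem \ref{rate}(i).

Finally, choose closed forms $\alpha_1,\dots,\alpha_{2g}$ that represent a basis of $H^1(S;\R)$ and vanish near $I$. For small $\alpha=\sum s_i\alpha_i$, the field $X/(1+\alpha(X))$ is locally Hamiltonian for the same form $\omega$ and the area form $(1+\alpha(X))\mu$. Its return map is still $T$. Its roof is $f$ plus the vector of periods of $\alpha$ over the $d$ return loops. These periods define a linear isomorphism from $\R^{2g}$ onto $H$, so the last part of Theorem \ref{special} gives Theorem \ref{rate}(ii).
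\end{proof}

\end{document}
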